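\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Que}{Question}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Invariants of a simple vertex algebra]
{Finite generation of the invariants of a simple vertex algebra
and the Noether bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a theorem of Hilbert, the invariants of a reductive group in a
finitely generated commutative algebra are finitely generated. For a
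finite group $G$ acting linearly, Noether \cite{No} showed that generators
of degree at most $|G|$ suffice. The same questions arise for the fixed
point subalgebras, or orbifolds, of vertex algebras. Some hypothesis is
needed here, since Hilbert's theorem fails for commutative vertex algebras
even when $|G|=2$, see \cite{LSS}. Positive results were obtained by Kac
and Radul \cite{KR} for $GL_n$ acting on a $\beta\gamma$-system, by Linshaw
\cite{Lin1,Lin2} for reductive groups acting on $\beta\gamma$-systems and
on affine vertex algebras of generic level, and by Creutzig and Linshaw
\cite{CL} for general free field algebras. Dong and Zhang \cite{DZ} proved
that rational vertex operator algebras are finitely generated. This covers
the orbifolds that are known to be rational, such as those of \cite{CM}.

All these arguments need a free field limit or rationality. Lian and
Linshaw \cite[Conjecture 1.1]{LiL} proposed simplicity as the right
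hypothesis, in the setting of strongly finitely generated vertex operator
algebras. In this paper we solve the problem for ordinary generation, for
all simple vertex algebras. We prove that if $V$ is simple and finitely
generated and $G$ is reductive, then $V^G$ is finitely generated
(Theorem~\ref{thm:hilbert}). No grading or conformal vector is required,
and $V$ need not be strongly finitely generated. For an arbitrary subgroup
$H$ of a faithfully acting reductive group $G$ we show that $V^H$ is
finitely generated if and only if $\C[G]^H$ is. Our generators are not
claimed to be strong generators, so under the hypotheses of the conjecture
of Lian and Linshaw we obtain its weak form only.

The proof is effective, and it yields a sharp analogue of Noether's bound
(Theorem~\ref{thm:noether}). Let $V$ be a simple self-dual vertex operator
algebra of CFT type, generated in weights at most $h$, and let $G$ be a
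finite group of order at least $3$. Then $V^G$ is generated in weights at
most $|G|^2h$, and this value is attained for every order and every $h$.
One may replace $|G|$ by $k$ whenever $G$ is defined by tensors of order at
most $k$, where $k\ge3$. For instance, the invariants of the Monster in the
Moonshine module are generated in weights at most $18$.

The general plan goes back to Linshaw \cite{Lin1}: classical invariant
theory bounds the number of factors in a generator, and the quadratic
invariants are used to bound the number of derivatives. For free fields the
second step relies on Wick's formula. We replace it by an identity that
uses only locality and the fact that the vacuum can be reached from the
generators. When $V$ has a non-degenerate invariant bilinear form, the
vacuum appears as the leading coefficient of an operator product, and this
is what makes the bound sharp.

\section{Notation and preliminaries}

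The ground field is $\C$. Algebraic groups act rationally, that is, every
vector lies in a finite-dimensional algebraic submodule. Reductive groups
need not be connected. We write $[y^p]f$ for the coefficient of $y^p$ in a
series $f$.

\subsection{Vertex algebras}\label{sec:va}
Our reference is \cite{LL}. Let $V$ be a vertex algebra with vacuum $\vac$,
translation operator $D$ and fields $Y(a,z)=\sum_n a(n)z^{-n-1}$. We use
the identities
\[
[D,Y(a,z)]=Y(Da,z)=\partial_zY(a,z),\qquad Y(a,z)b=e^{zD}Y(b,-z)a,
\]
and locality: if $N\ge0$ and $a(n)b=0$ for $n\ge N$, then
$(z-w)^N[Y(a,z),Y(b,w)]=0$. We also need the following form of
associativity \cite[Proposition 4.5.7]{LL}. If $L\ge0$ and
$a(j)v=b(j)v=0$ for $j\ge L$, then
\begin{equation}\label{eq:single}
b(n)a(m)v=\sum_{p,q}\lambda_{pq}\,\big(b(p)a\big)(q)v,
\end{equation}
where the sum is finite and the numbers $\lambda_{pq}$ depend only on
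$m$, $n$ and $L$.

A subalgebra contains $\vac$ and is closed under all products $a(n)b$,
hence also under $D$. The subalgebra generated by a subspace $E$ is spanned
by the vectors $a_1(m_1)\cdots a_n(m_n)\vac$ with $a_i\in E$ and
$m_i\in\Z$. An ideal is a subspace stable under $D$ and all $a(n)$, and
$V\ne0$ is \emph{simple} if its only ideals are $0$ and $V$.

A grading $V=\bigoplus V_d$ by \emph{weights} satisfies $\vac\in V_0$ and
$V_i(n)V_j\subseteq V_{i+j-n-1}$. It is of \emph{CFT type} if $V_d=0$ for
$d<0$ and $V_0=\C\vac$. In a vertex operator algebra the spaces $V_d$ are
finite-dimensional, the conformal vector is denoted by $\omega$, and
$L_n=\omega(n+1)$. Automorphisms of a vertex operator algebra are assumed
to fix $\omega$.

\subsection{Regularized products}\label{sec:P}
Let $F\subseteq V$ be a finite-dimensional subspace. Fix an even integer
$N\ge0$ such that $a(n)b=0$ for all $a,b\in F$ and $n\ge N$. For
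$t=a_1\otimes\cdots\otimes a_n\in F^{\otimes n}$ and $z=(z_1,\dots,z_n)$ put
\[
\cY(t;z)=\prod_{i<j}(z_i-z_j)^N\;Y(a_1,z_1)\cdots Y(a_n,z_n),
\qquad P(t;z)=\cY(t;z)\vac,
\]
and extend linearly in $t$. For $n=0$ we have $P(1)=\vac$. By locality
these series do not change when the factors of $t$ and the variables are
permuted simultaneously. Moving $a_i$ to the last place shows that $P(t;z)$
has no negative powers of $z_i$. Thus $P(t;z)\in V[[z_1,\dots,z_n]]$.
Since $D\vac=0$,
\begin{equation}\label{eq:transl}
DP(t;z)=(\partial_{z_1}+\cdots+\partial_{z_n})P(t;z).
\end{equation}
For a variable $c$ we abbreviate $(c+y_1,\dots,c+y_m)$ to $c+y$.
The following facts are standard consequences of locality.

\begin{Prop}\label{prop:P}
\begin{enumerate}
\item[(a)] For fixed $m_1,\dots,m_n$ the linear map
$a_1\otimes\cdots\otimes a_n\mapsto a_1(m_1)\cdots a_n(m_n)\vac$ is a
finite linear combination of the maps $t\mapsto[z^\gamma]P(t;z)$.
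\item[(b)] For $s\in F^{\otimes m}$ and $t\in F^{\otimes n}$ we have, in
$V((c))[[y,w]]$,
\begin{equation}\label{eq:product}
P(s\otimes t;\,c+y,\,w)=\prod_{i,j}(c+y_i-w_j)^N\;
Y\big(P(s;y),c\big)\,P(t;w).
\end{equation}
\end{enumerate}
\end{Prop}

\begin{proof}
(a) The series $Y(a_1,z_1)\cdots Y(a_n,z_n)\vac$ lies in
$V((z_1))\cdots((z_n))$, so it is the product of $P(t;z)$ and the expansion
of $\prod_{i<j}(z_i-z_j)^{-N}$ in $\C((z_1))\cdots((z_n))$. This expansion
is homogeneous. Hence a given coefficient of the product involves only one
homogeneous component of $P(t;z)$.

(b) Let $v\in V$, and choose $L\ge0$ with $a(j)v=0$ for $a\in F$ and
$j\ge L$. By locality,
\[
Q(z,u):=\prod_i(z_i-u)^L\;\cY(s;z)Y(v,u)\vac
=\prod_i(z_i-u)^L\;Y(v,u)P(s;z).
\]
The first expression has no negative powers of $u$ and the second has none
of the $z_i$. So $Q$ is a power series, and as in \eqref{eq:transl} we have
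$e^{cD}Q(z,u)=Q(c+z,c+u)$. Since $\cY(s;z)v=\prod_i z_i^{-L}\,Q(z,0)$, the
substitution $z=c+y$ in $\cY(s;z)v$ gives an element of $V((c))[[y]]$.
Moreover,
\begin{align*}
Q(c+y,0)=e^{cD}Q(y,-c)
&=\prod_i(c+y_i)^L\;e^{cD}Y(v,-c)P(s;y)\\
&=\prod_i(c+y_i)^L\;Y\big(P(s;y),c\big)v.
\end{align*}
As $c+y_i$ is invertible in $\C((c))[[y]]$, we get
$\cY(s;c+y)v=Y(P(s;y),c)v$. Apply this to the coefficients $v$ of $P(t;w)$
and use $P(s\otimes t;z,w)=\prod_{i,j}(z_i-w_j)^N\,\cY(s;z)P(t;w)$.
\end{proof}

\subsection{Invariant tensors}\label{sec:tensors}
Let $X$ be a finite-dimensional space with a non-degenerate symmetric
bilinear form $(\cdot|\cdot)$. Choose an orthonormal basis $\{x_i\}$ and
put $\kappa=\sum_ix_i\otimes x_i$. Elements of $X^{\otimes n}$ are called
tensors of \emph{order} $n$. A tensor is \emph{generated} by a set $S$ of
tensors if it can be obtained from $S\cup\{1,\kappa\}$ by taking linear
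combinations, tensor products, permutations of factors, and contractions
\[
x\otimes x'\otimes t\mapsto(x|x')\,t.
\]
If a group $G$ acts on $X$ orthogonally, we say that its invariant tensors
are \emph{generated in order $k$} when all of them are generated by those
of order at most $k$.

The next proposition collects what we need from classical invariant theory.
Part (c) is a form of a theorem of Schrijver \cite{Sch}. A subgroup
$H\subseteq G$ acts on $\C[G]$ by right translations.

\begin{Prop}\label{prop:tensors}
Let a reductive group $G$ act on $X$ orthogonally.
\begin{enumerate}
\item[(a)] If $H\subseteq G$ is a subgroup and $\C[G]^H$ is finitely
generated, then the $H$-invariant tensors are generated in some finite
order.
\item[(b)] If $G$ is finite, its invariant tensors are generated in order
$|G|$.
\item[(c)] If the image of $G$ is the pointwise stabilizer in $O(X)$ of a
set of tensors of order at most $k$, then the $G$-invariant tensors are
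generated in order $k$.
\end{enumerate}
\end{Prop}

\begin{proof}
The invariant tensors of order $n$ are the multilinear elements of
$\C[X^{\oplus n}]^H$. If these algebras are generated in degrees at most
$k$ for all $n$, then taking multilinear components writes every invariant
tensor as a sum of permuted tensor products of invariant tensors of order
at most $k$. For finite $H=G$ one can take $k=|G|$ by Noether's theorem
\cite{No}, which gives (b).

For (a), the transfer principle \cite[\S9]{Gr} gives
$\C[X^{\oplus n}]^H\cong(\C[X^{\oplus n}]\otimes\C[G]^H)^G$, and this
algebra is finitely generated by Hilbert's theorem. By Weyl's polarization
theorem \cite{We}, a bound on the degrees of the generators for $n=\dim X$
is valid for all $n$.

For (c), choose a real form $X_\R$ on which $(\cdot|\cdot)$ is positive
definite and which is stable under a maximal compact subgroup of $G$. Each
space $(X^{\otimes n})^G$ then has a real basis. List the basis vectors for
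all $n\le k$ as $\tau=(t_1,\dots,t_l)$, a point of a real space
$T=\bigoplus_iX_\R^{\otimes n_i}$. Let $s$ be any $G$-invariant tensor. The
stabilizer of $\tau$ in $O(X_\R)$ lies in the image of $G$, so
$g\tau\mapsto gs$ is a well-defined continuous map on the compact orbit
$O(X_\R)\tau$. Approximate it uniformly by polynomial maps on $T$ and
average them over $O(X_\R)$. We see that $s$ is a limit of values $f(\tau)$
of equivariant polynomial maps $f$. These values form a subspace of a
finite-dimensional space, so $s=f(\tau)$ for some such $f$. By the first
fundamental theorem for the orthogonal group \cite{We}, the tensor
$f(\tau)$ is generated by $t_1,\dots,t_l$.
\end{proof}

\section{Contractions in a vertex algebra}\label{sec:contr}

Let $G$ be a reductive group acting on $V$ by automorphisms and acting
orthogonally on a space $X$ as in \S\ref{sec:tensors}.

\begin{Def}\label{def:contr}
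A \emph{realization} of the form $(\cdot|\cdot)$ in $V$ is a finite family
of integers $m_\alpha$ and $G$-equivariant linear maps
$\theta_\alpha,\eta_\alpha:X\to V$ such that
\begin{equation}\label{eq:real}
\sum_\alpha(\theta_\alpha x)(m_\alpha)(\eta_\alpha x')=(x|x')\,\vac
\qquad\text{for all }x,x'\in X.
\end{equation}
\end{Def}

Simplicity enters the proof of finite generation only through the next
proposition. Its proof is a density argument of the kind used by Dong and
Mason \cite{DM}.

\begin{Prop}\label{prop:real}
Let $V$ be simple and finitely generated, and let $E\subseteq V$ be a
finite-dimensional $G$-submodule. Then the natural symmetric form on
$X=E\oplus E^*$ has a realization in $V$.
\end{Prop}

\begin{proof}
Let $U$ be the associative algebra of operators on $V$ generated by $D$ and
all $a(n)$. The $U$-module $V$ is irreducible and has countable dimension
over $\C$, so its endomorphisms are scalars.

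Let $Z\subseteq V$ be an irreducible $G$-submodule. Consider the linear
maps $Z\to V$ that are finite sums of maps $a(m)D^j$. They include the
inclusion $\vac(-1)$. They are stable under composition with $D$, because
$[D,a(m)]=(Da)(m)$. They are also stable under composition with $b(n)$, by
\eqref{eq:single} applied with one $L$ for the whole space $D^jZ$. Hence
every element of $U$ restricts to such a map. By the density theorem, for
each $\xi\in Z^*$ some element of $U$ acts on $Z$ as
$v\mapsto\xi(v)\vac$. Letting $\xi$ run over a basis, we obtain linear maps
$\theta_{mj}:Z^*\to V$, almost all zero, with
\begin{equation}\label{eq:Z}
\sum_{m,j}(\theta_{mj}\xi)(m)D^jv=\xi(v)\vac
\qquad(\xi\in Z^*,\ v\in Z).
\end{equation}
The left side defines an equivariant linear map from a direct sum of copies
of $\Hom(Z^*,V)$ to $\Hom(Z^*\otimes Z,V)$, and the right side is
invariant. Since $G$ is reductive, the $\theta_{mj}$ can be taken
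equivariant. One of them is non-zero, so $Z^*$ also occurs in $V$.

It follows that $X=\bigoplus_sZ_s$, where each $Z_s$ is irreducible and can
be identified with a submodule of $V$. Apply \eqref{eq:Z} to $Z_s$, taking
for $\xi$ the restriction of $(x|\cdot)$ to $Z_s$ and for $v$ the component
of $x'$ in $Z_s$. The sum over $s$ has the form \eqref{eq:real}.
\end{proof}

Until the end of \S\ref{sec:coeff} we fix a realization and a finite set
$\Phi$ of equivariant maps $X\to V$ that contains all $\theta_\alpha$ and
$\eta_\alpha$. The algebra $V$ need not be simple. Let $F$ be the sum of
the images of the maps in $\Phi$, and choose $N$ as in \S\ref{sec:P}. The
terms of \eqref{eq:real} with $m_\alpha\ge N$ vanish, and we discard them.
Put
\[
r_\alpha=N-1-m_\alpha\ge0,\qquad r=\max_\alpha r_\alpha,\qquad M=2N+r.
\]
A realization allows us to remove two factors from a regularized product.

\begin{Lem}\label{lem:contr}
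Let $n\ge0$ and $q=\prod_{j=1}^n(c-w_j)$. There is a polynomial $g(y,c,w)$
such that for all $x,x'\in X$ and $t\in F^{\otimes n}$,
\begin{equation}\label{eq:contr}
(x|x')\,q^M P(t;w)=\sum_\alpha\,[y^{r_\alpha}]\;g\cdot
P(\theta_\alpha x\otimes\eta_\alpha x'\otimes t;\ c+y,\,c,\,w).
\end{equation}
Here $y$ is a single variable.
\end{Lem}

\begin{proof}
Put $q_y=\prod_j(c+y-w_j)$. In the expansion of $q_y^{-N}$ in powers of
$y$, the coefficient of $y^l$ has denominator dividing $q^{N+l}$. So there
is a polynomial $g$ with $g\,q_y^N\equiv q^{N+r}\pmod{y^{r+1}}$. For
$a,b\in F$ we have $P(a\otimes b;y,0)=y^NY(a,y)b$, and \eqref{eq:product}
becomes
\[
P(a\otimes b\otimes t;\ c+y,\,c,\,w)
=q_y^N\,q^N\;Y\big(y^NY(a,y)b,\,c\big)P(t;w).
\]
Multiply by $g$ and take the coefficient of $y^{r_\alpha}$. On the right we
get $q^M\,Y(a(m_\alpha)b,c)P(t;w)$. Now set $a=\theta_\alpha x$,
$b=\eta_\alpha x'$, sum over $\alpha$ and use \eqref{eq:real}.
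\end{proof}

\section{The coefficients of a tensor}\label{sec:coeff}

For $\varphi=(\varphi_1,\dots,\varphi_n)\in\Phi^n$ and $t\in X^{\otimes n}$
write $\varphi t=(\varphi_1\otimes\cdots\otimes\varphi_n)t$. Let $W_d(t)$
be the span of the vectors
\[
[z^\gamma]P(\varphi t;z),\qquad\varphi\in\Phi^n,\quad|\gamma|\le d,
\]
and put $W(t)=\bigcup_dW_d(t)$. Each $W_d(t)$ is finite-dimensional.

\begin{Thm}\label{thm:coeff}
Let $t_1,\dots,t_l$ be tensors of orders $n_1,\dots,n_l$. Let $A$ be the
subalgebra of $V$ generated by the finite-dimensional spaces
\[
W_{2M+r+1}(\kappa)\qquad\text{and}\qquad
W_{Mn_i(n_i-1)/2}(t_i),\quad i=1,\dots,l.
\]
Then $W(t)\subseteq A$ for every tensor $t$ generated by $t_1,\dots,t_l$.
\end{Thm}

The main step is the lemma below. We multiply $t$ by $\kappa$ and contract
one factor of $\kappa$ with one factor of $t$. This gives back $t$, with
one of its variables displaced, and the expansion in the displacement
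produces derivatives.

\begin{Lem}\label{lem:raise}
Let $t\in X^{\otimes n}$. If a subalgebra $A\subseteq V$ contains
$W_{nM+r+1}(\kappa)$ and $W_{Mn(n-1)/2}(t)$, then it contains $W(t)$.
\end{Lem}

\begin{proof}
We may assume $n\ge1$. Suppose that $W_d(t)\subseteq A$ for some
$d\ge Mn(n-1)/2$. Fix $\varphi\in\Phi^n$, and let
$\bar P\in(V/A)[z_1,\dots,z_n]$ be the homogeneous component of degree
$d+1$ of $P(\varphi t;z)$, taken modulo $A$. By induction on $d$ it is
enough to show that $\bar P=0$.

\subsubsection*{Step 1}
Write $t=\sum_ix_i\otimes t_i$ and put
$t_i'=(\varphi_2\otimes\cdots\otimes\varphi_n)t_i$. Apply
\eqref{eq:contr} to $x=x_j$, $x'=x_i$ and the tensor
$\varphi_1x_j\otimes t_i'$, and sum over $i$ and $j$. After interchanging
the second and the third factors on the right, we get
\begin{equation}\label{eq:key}
q^MP(\varphi t;w)=\sum_\alpha\,[y^{r_\alpha}]\;g\cdot
P(\kappa_\alpha\otimes s_\alpha;\ c+y,\,w_1,\,c,\,w_2,\dots,w_n),
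\end{equation}
where
\[
\kappa_\alpha=(\theta_\alpha\otimes\varphi_1)\kappa,\qquad
s_\alpha=(\eta_\alpha\otimes\varphi_2\otimes\cdots\otimes\varphi_n)t.
\]
Both sides of \eqref{eq:key} are power series. Substitute $w_1=c+u$, take
the coefficient of $u^K$ with $K=nM+1$, and then take the homogeneous
component of degree $d$ in $c,w_2,\dots,w_n$.

\subsubsection*{Step 2}
On the right side of \eqref{eq:key} the result has coefficients in $A$.
Indeed, by \eqref{eq:product},
\begin{multline*}
P(\kappa_\alpha\otimes s_\alpha;\ c+y,\,c+u,\,z)\\
=\prod_j(c+y-z_j)^N(c+u-z_j)^N\;
Y\big(P(\kappa_\alpha;y,u),c\big)\,P(s_\alpha;z).
\end{multline*}
So the coefficient of $c^my^pu^ez^\gamma$ in this series is a linear
combination of products $b(i)v$ with $b\in W_{p+e}(\kappa)$,
$v\in W_{|\gamma|}(t)$ and $i\in\Z$. It vanishes for $m<0$, because the
left side is a power series. Now put $z=(c,w_2,\dots,w_n)$ and multiply by
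the polynomial $g$. The coefficients that contribute to the component
chosen in Step 1 satisfy $p\le r$, $e\le K$ and $m+|\gamma|\le d$. Hence
they involve only $b\in W_{K+r}(\kappa)$ and $v\in W_d(t)$, and both of
these spaces lie in $A$.

\subsubsection*{Step 3}
On the left side of \eqref{eq:key} we have
$q^M=(-u)^M\prod_{j\ge2}(c-w_j)^M$. Put $\ell=(n-1)M$, so that
$K-M=\ell+1$. The coefficient of $u^K$ is a non-zero multiple of
\[
\prod_{j\ge2}(c-w_j)^M\cdot
\partial_c^{\,\ell+1}P(\varphi t;\,c,w_2,\dots,w_n).
\]
The product in front has degree $\ell$, so the component of degree $d$
comes from the component of degree $d+1$ of $P$. Multiplication by a
non-zero polynomial is injective on polynomials with coefficients in $V/A$.
Therefore Step 2 gives $\partial_{z_1}^{\,\ell+1}\bar P=0$. The spaces
$W_d(t)$ do not change when the factors of $t$ are permuted, so the same
argument applies to the other variables. Thus $\bar P$ has degree at most
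$\ell$ in each variable.

\subsubsection*{Step 4}
By \eqref{eq:transl} and $DW_d(t)\subseteq A$ we have
$\sum_i\partial_{z_i}\bar P=0$. The polynomials of degree at most $\ell$ in
each of $n$ variables form the $n$-th tensor power of the
$(\ell+1)$-dimensional irreducible $sl_2$-module. The lowering operator is
$\sum_i\partial_{z_i}$, and a homogeneous polynomial of degree $e$ has
$sl_2$-weight $2e-n\ell$. The kernel of the lowering operator lies in
non-positive weights. (This classical bound is also used for correlation
functions in \cite[Lemma 3.2]{DGRZ}.) Since $2(d+1)>n\ell$, we conclude
that $\bar P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
Call a tensor $t$ good if $W(t)\subseteq A$. Lemma~\ref{lem:raise} with
$n=2$ shows that $\kappa$ is good. Then the same lemma shows that each
$t_i$ is good. Scalars are good, and so are linear combinations and
permutations of good tensors.

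If $s$ and $t$ are good, all coefficients of the right side of
\eqref{eq:product}, written for $\varphi s$ and $\varphi't$, lie in $A$.
Taking the coefficient of $c^0$ shows that $s\otimes t$ is good.

Finally, let $t'\in X^{\otimes n}$ be the contraction of a good tensor. By
\eqref{eq:contr} the coefficients of $q^MP(\varphi t';w)$ lie in $A$ for
every $\varphi\in\Phi^n$. The coefficient of $c^{nM}$ in this series is
$P(\varphi t';w)$, so $t'$ is good.
\end{proof}

\section{Generators of the invariants}

\subsection{Finite generation}

\begin{Thm}\label{thm:hilbert}
Let $V$ be a simple finitely generated vertex algebra, and let a reductive
group $G$ act on $V$ by automorphisms.
\begin{enumerate}
\item[(a)] The vertex algebra $V^G$ is finitely generated.
\item[(b)] Suppose that the action is faithful, and let $H\subseteq G$ be
any subgroup. Then $V^H$ is finitely generated if and only if the
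commutative algebra $\C[G]^H$ is finitely generated.
\end{enumerate}
\end{Thm}

We first record how the invariants are expressed through tensors.

\begin{Lem}\label{lem:span}
In the setting of \S\ref{sec:coeff}, assume that the image of some
$\pi\in\Phi$ generates $V$. Then for every subgroup $H\subseteq G$ the
space $V^H$ is the sum of the spaces $W(t)$ over all $H$-invariant
tensors $t$.
\end{Lem}

\begin{proof}
The maps $t\mapsto[z^\gamma]P(\varphi t;z)$ are $G$-equivariant, so
$W(t)\subseteq V^H$ for $H$-invariant $t$. By
Proposition~\ref{prop:P}(a), their sum
$\bigoplus_{n,\varphi,\gamma}X^{\otimes n}\to V$ is surjective. Since $G$
is reductive, it has a $G$-equivariant section. Hence it remains surjective
on $H$-invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Choose a finite-dimensional $G$-submodule $E$ that generates $V$, and put
$X=E\oplus E^*$. Take a realization given by Proposition~\ref{prop:real}.
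Let $\Phi$ consist of its maps and the projection $\pi:X\to E$.

Suppose that $\C[G]^H$ is finitely generated. By
Proposition~\ref{prop:tensors}(a), all $H$-invariant tensors are generated
by finitely many of them, say $t_1,\dots,t_l$. The subalgebra $A$ of
Theorem~\ref{thm:coeff} is generated by finitely many elements of $V^H$,
and it contains $W(t)$ for all $H$-invariant $t$. So $A=V^H$ by
Lemma~\ref{lem:span}. This proves one implication in (b). Faithfulness was
not used, and $H=G$ gives (a).

Assume now that $G$ acts faithfully. We claim that every irreducible
$G$-module occurs in $V$. The module $X$ is faithful and self-dual, so
every irreducible module occurs in some $X^{\otimes n}$. It remains to
check that $W(t)=0$ implies $t=0$. If $W(t)=0$, then $W(s\otimes t)=0$ for
every $s\in X^{\otimes n}$ by \eqref{eq:product}. By \eqref{eq:contr} the
vanishing of $W$ is preserved by contractions. After $n$ contractions we
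get $(s|t)\vac=0$ for all $s$, so $t=0$.

Let $S$ be a finite generating set of $V^H$. Let $R\subseteq\C[G]^H$ be the
subalgebra generated by the functions $g\mapsto\lambda(gv)$ with $v\in S$
and $\lambda\in V^*$. These functions span a finite-dimensional space, so
$R$ is finitely generated. The vectors $v\in V$ whose orbit map
$g\mapsto gv$ belongs to $V\otimes R$ form a subalgebra of $V$. It contains
$S$, and therefore it contains $V^H$. By the claim, $R$ contains the
functions $g\mapsto\lambda(gv)$ for all irreducible $G$-modules $Z$, all
$v\in Z^H$ and all $\lambda\in Z^*$. These functions span $\C[G]^H$, since
$\C[G]=\bigoplus_ZZ^*\otimes Z$. Hence $R=\C[G]^H$.
\end{proof}

\begin{Rem}
Dong and Griess \cite{DG} proved that the automorphism group of a finitely
generated vertex operator algebra is an algebraic group. By
Theorem~\ref{thm:hilbert} this applies to every reductive orbifold of a
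simple finitely generated vertex operator algebra.
\end{Rem}

\subsection{The Noether bound}
Let $V$ be graded of CFT type, and let $h\ge1$. For $a,b\in V_h$ we have
$a(n)b=0$ when $n\ge2h$, and we define a bilinear form on $V_h$ by
\begin{equation}\label{eq:form}
a(2h-1)b=(a|b)\,\vac.
\end{equation}
Skew-symmetry shows that this form is symmetric. It is preserved by all
automorphisms that preserve the grading.

A vertex operator algebra is \emph{self-dual} if it has a non-degenerate
invariant bilinear form. By Li's theorem \cite{Li}, see also \cite{Ro},
invariant forms correspond to linear functionals on $V_0/L_1V_1$. So for a
simple algebra of CFT type self-duality is equivalent to $L_1V_1=0$.

\begin{Thm}\label{thm:noether}
Let $V$ be a simple self-dual vertex operator algebra of CFT type,
generated by vectors of weight at most $h$, where $h\ge1$. Let a reductive
group $G$ act on $V$ by automorphisms.
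\begin{enumerate}
\item[(a)] If $G$ is finite and $|G|\ge3$, then $V^G$ is generated by
vectors of weight at most $|G|^2h$. If $|G|=2$, weights at most $8h+1$
suffice.
\item[(b)] If $k\ge3$ and the image of $G$ is the pointwise stabilizer in
$O(V_h)$ of a set of tensors of order at most $k$, then $V^G$ is generated
by vectors of weight at most $k^2h$.
\end{enumerate}
\end{Thm}

The group $O(V_h)$ refers to the form \eqref{eq:form}. The first of the two
lemmas below shows that this form is non-degenerate.

\begin{Lem}\label{lem:top}
For $V$ as in Theorem~\ref{thm:noether}, the space $V_h$ generates $V$, and
the form \eqref{eq:form} on $V_h$ is non-degenerate.
\end{Lem}

\begin{proof}
Put $Q_d=V_d\cap\ker L_1$, so that $Q_1=V_1$. For $a\in Q_d$ we have
$L_1D^ja=j(2d+j-1)D^{j-1}a$. By induction on $n$ it follows that $L_1D$ is
invertible on $V_n$ and
\[
V_n=\bigoplus_{d=1}^nD^{n-d}Q_d\qquad(n\ge1).
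\]
In particular $L_1V_n=V_{n-1}$ for $n\ge2$. If $h\ge2$, the operator $L_1$
is a non-zero multiple of $(D^{h-2}\omega)(h)$. So the subalgebra generated
by $V_h$ is stable under $L_1$ and contains $V_1,\dots,V_h$. This proves
the first assertion, which is trivial for $h=1$.

Let $\langle\cdot,\cdot\rangle$ be the invariant form with
$\langle\vac,\vac\rangle=1$. Different weight spaces are orthogonal, the
adjoint of $D$ is $L_1$, and the adjoint of $a(m)$ for $a\in Q_d$ is
$(-1)^da(2d-m-2)$. The decomposition $V_d=Q_d\oplus DV_{d-1}$ is
orthogonal, so the form is non-degenerate on $Q_d$. For $a\in Q_d$ and
$b\in Q_e$ the adjoint formulas give
\[
\langle\vac,Y(D^ia,z)D^jb\rangle
=(-1)^{d+j}\langle a,b\rangle\;\partial_z^{\,i+j}z^{-2d}.
\]
Therefore the summands $D^{h-d}Q_d$ of $V_h$ are orthogonal with respect to
\eqref{eq:form}, and $(D^{h-d}a\,|\,D^{h-d}b)$ is a fixed non-zero multiple
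of $\langle a,b\rangle$ for $a,b\in Q_d$.
\end{proof}

\begin{Lem}\label{lem:weights}
Let $V$ be a graded vertex algebra of CFT type, not necessarily simple,
with an action of a reductive group $G$. Assume that $V$ is generated by a
finite-dimensional $G$-submodule $X\subseteq V_h$ on which the form
\eqref{eq:form} is non-degenerate, and that the $G$-invariant tensors on
$X$ are generated in order $k$. Then $V^G$ is generated by finitely many
vectors of weight at most $\max(k^2h,\,8h+1)$.
\end{Lem}

\begin{proof}
Formula \eqref{eq:form} is a realization with one term. Let $\Phi$ consist
of the inclusion $X\to V$, and take $N=2h$. Then $r=0$ and $M=4h$. For
$t\in X^{\otimes n}$ a coefficient of degree $d$ of $P(t;z)$ has weight
\[
nh+d-hn(n-1).
\]
For $d\le Mn(n-1)/2=2hn(n-1)$ this is at most $n^2h$. For $t=\kappa$ and
$d\le2M+1$ it is at most $8h+1$. Apply Theorem~\ref{thm:coeff} to a basis
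of the invariant tensors of order at most $k$, and use
Lemma~\ref{lem:span}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noether}]
By Lemma~\ref{lem:top} we can apply Lemma~\ref{lem:weights} to $X=V_h$. The
order $k$ is supplied by Proposition~\ref{prop:tensors}(b) in case (a), and
by Proposition~\ref{prop:tensors}(c) in case (b). For $k\ge3$ we have
$8h+1\le k^2h$.
\end{proof}

We show in \S\ref{sec:lattice} that the bound $|G|^2h$ is attained. For
groups of order $2$ the same example and Theorem~\ref{thm:noether} only
place the optimal bound between $4h$ and $8h+1$.

\begin{Que}
Does the bound $|G|^2h$ hold for $|G|=2$ as well?
\end{Que}

\section{Examples}

\subsection{Lattice vertex algebras}\label{sec:lattice}
Let $V=V_{\Z\alpha}$ be the lattice vertex operator algebra with
$(\alpha,\alpha)=2h$, see \cite{FLM,LL}. It is simple, self-dual and of CFT
type, and it is generated by the vectors $e^{\pm\alpha}$ of weight $h$. Let
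the group $G$ of $n$-th roots of unity act so that $\zeta$ multiplies the
Fock space of $m\alpha$ by $\zeta^m$. Then $V^G=V_{\Z n\alpha}$. All its
vectors of weight less than $n^2h$ lie in the Heisenberg subalgebra, which
is proper. So the bound of Theorem~\ref{thm:noether}(a) is sharp for all
$n\ge3$ and $h\ge1$.

The algebra $V_\Lambda$ is simple and finitely generated for every
non-degenerate even lattice $\Lambda$. Thus Theorem~\ref{thm:hilbert}
applies to indefinite lattices too, although the weights of $V_\Lambda$ are
then not bounded below.

\subsection{The Moonshine module}
The algebra $V^\natural$ is simple, has $V^\natural_1=0$ and is generated
by the Griess algebra $V^\natural_2$, see \cite{FLM}. The Monster
$\mathbb M$ is the full group of automorphisms of the Griess algebra with
its form \cite{Ti}. In other words, it is the stabilizer in
$O(V^\natural_2)$ of the trilinear form $(a(1)b\,|\,c)$.
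Theorem~\ref{thm:noether}(b) with $h=2$ and $k=3$ shows that
$(V^\natural)^{\mathbb M}$ is generated by vectors of weight at most $18$.

\subsection{Affine vertex algebras}
Let $\g$ be a finite-dimensional simple Lie algebra, and let $V$ be its
universal affine vertex algebra of any non-zero level. It is generated by
$X=V_1=\g$, and the form \eqref{eq:form} is a non-zero multiple of the
Killing form. By Lemma~\ref{lem:weights} and
Proposition~\ref{prop:tensors}(a), the algebra $V^G$ is finitely generated
for every reductive $G\subseteq\Aut\g$. This includes the critical level
and the other levels at which $V$ is not simple. The group $\Aut\g$ is the
stabilizer in $O(\g)$ of the trilinear form $([a,b]\,|\,c)$. Hence
$V^{\Aut\g}$ is generated in weights at most $9$, whatever the rank
of $\g$.

\subsection{Infinitely generated invariants}
Nagata \cite{Na} found a subgroup $H\subset GL_m$ for which $\C[\C^m]^H$ is
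not finitely generated. By the transfer principle, $\C[GL_m]^H$ is not
finitely generated either. The group $GL_m\subset O_{2m}$ acts faithfully
on the Heisenberg vertex algebra $V$ of rank $2m$, which is simple. By
Theorem~\ref{thm:hilbert}(b), the algebra $V^H$ is not finitely generated.
So reductivity cannot be dropped from Theorem~\ref{thm:hilbert}(a).

Neither can simplicity, as the following known example shows,
cf.\ \cite{LSS}. Let $V=\C[x,Dx,D^2x,\dots]$ be the free commutative vertex
algebra on one generator, and let $G=\{\pm1\}$ act by $x\mapsto\pm x$. The
products of $V$ respect the polynomial degree. If $V^G$ were finitely
generated, its quadratic part would be a finitely generated
$\C[D]$-module. But this part is the space of symmetric polynomials in two
variables $u,v$, with $D$ acting as multiplication by $u+v$, and it has
infinite rank.

\end{document}
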